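\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cc}{\mathfrak c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Nonlinear wave-damping structure of Vlasov--Maxwell in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
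\maketitle

\begin{abstract}
We prove nonlinear Landau damping for the relativistic Vlasov--Maxwell system of an electron--positron plasma filling $\R^3$. The background is a Maxwell--J\"uttner distribution of any temperature, or any other smooth, rapidly decaying, nonincreasing isotropic profile. The disturbances are localized and axisymmetric, and the two species are mirror images of each other, so that they carry current but no charge. Their field-free part may be arbitrarily large. The solution is global, the electromagnetic field decays at the optimal rate $t^{-3/2}$, and the particles scatter to free transport. The field is the sum of an undamped Klein--Gordon-type wave and a faster decaying Landau-damped part. To our knowledge this is the first nonlinear asymptotic stability theorem for a nontrivial homogeneous equilibrium of the collisionless Vlasov--Maxwell system in the whole space.
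\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
\subsection{The problem}

A collisionless plasma of positrons and electrons is governed by the relativistic Vlasov--Maxwell system
\begin{equation}\label{VM}
\left\{\begin{aligned}
&\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_pF_\pm=0,\qquad v=p/\br p,\\
&\partial_tE=\nabla\times B-j,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0,\\
&(\rho,j)=\int_{\R^3}(1,v)(F_+-F_-)\,dp,
\end{aligned}\right.
\end{equation}
where $(x,p)\in\R^3\times\R^3$ and $\br p=\sqrt{1+|p|^2}$. We study it near the equilibria $F_\pm=\mu$, $E=B=0$, with
\begin{equation}\label{mu}
\mu(p)=\varphi(\br p),\qquad \varphi\in C^\infty([1,\infty)),\quad\varphi'\le0,\quad\varphi\not\equiv0,
\end{equation}
where $\varphi$ and its derivatives decay faster than any power. The main example is thermal equilibrium, the Maxwell--J\"uttner distribution $\mu=Ce^{-\br p/T}$.

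Landau \cite{Landau} predicted that the field of a disturbed plasma decays without collisions. On the torus, Mouhot and Villani \cite{MV} proved this for the nonlinear Vlasov--Poisson system. The screened problem on $\R^3$ was treated in \cite{BMM18,HNR21}. Without screening the picture changes. Bedrossian, Masmoudi and Mouhot \cite{BMM}, and independently Han-Kwan, Nguyen and Rousset \cite{HNRlin}, showed that the linearized field is the sum of a Klein--Gordon-type wave and a Landau-damped part. Self-consistent magnetic fields and nonlinear effects are both named in \cite{BMM} as directions for further work. Here we include the two together.

The linearized Vlasov--Maxwell system was analyzed by Han-Kwan, Nguyen and Rousset \cite{HNRVM}; see \cite{LNX,Smith} for recent related linear results. The closest nonlinear result is that of T.~Nguyen \cite{N}. He treats compactly supported equilibria for a model in which Maxwell's equations are replaced by a scalar Klein--Gordon equation, and records the Vlasov--Maxwell problem as open. For unscreened Vlasov--Poisson, nonlinear damping near the Poisson equilibrium is proved in \cite{IPWW,IN}; there the waves are damped at the rate of phase mixing. For \eqref{VM} with finite mass, decay is classical for small or nearly neutral data \cite{GS87,GSch}, and a preprint \cite{OAI} addresses global regularity for large data with one species.

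A background $\mu\ne0$ creates two difficulties that are absent near vacuum. First, light acquires a mass. It then fills the interior of the light cone, where the particles are, and has size $t^{-3/2}$ there. Second, induced currents shield slowly varying magnetic fields, so that a mode of small wave number $k$ decays only like $e^{-c|k|^3t}$. A magnetic field therefore lingers in the region $|x|\les t^{1/3}$. Since $\nabla_pF_\pm$ grows like $t$, neither part of the field can be treated by its size alone.

\subsection{Main results}

Let $O(2)$ act on $\R^3$ by the rotations about the $x_3$-axis and the reflections in planes containing that axis. We call the latter \emph{mirrors}. We consider data with $B=\nabla\times A$ such that, for all $R\in O(2)$,
\begin{equation}\label{sym}
F_\pm(Rx,Rp)=F_{\pm\det R}(x,p),\qquad (A,E)(Rx)=\det R\,(RA,RE)(x).
\end{equation}
Thus $F_+$ is any axisymmetric function, $F_-$ is its mirror image, $E$ is toroidal and $B$ is poloidal, as for a current loop. Such mirror relations are familiar from the theory of purely magnetic equilibria \cite{LS}. The class is preserved by \eqref{VM}. Every point is fixed by a mirror, so $\rho=\nabla\cdot E=\nabla\cdot A=0$.

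Fix $R_0>0$. We take data satisfying \eqref{sym} of the form
\begin{equation}\label{data}
F_\pm(0)=\mu+f_*+f^{in}_\pm,\qquad E(0)=E_{in},\qquad B(0)=\nabla\times A_{in}.
\end{equation}
Here $f_*,f^{in}_\pm,E_{in},A_{in}$ are smooth and supported in $|x|\le R_0$, the functions $f_*,f_\pm^{in}$ are Schwartz in $p$, and $f_*$ is $O(2)$-invariant. No smallness is required of $f_*$. It generates the field-free solution
\[
F_\pm=F_*:=\mu(p)+f_*(x-tv,p).
\]
The size of the remaining data is
\[
\ep:=\|(A_{in},E_{in})\|_{C^N}+\sum_{\pm}\sum_{|\alpha|\le N}\|\br p^N\partial_{x,p}^\alpha f^{in}_\pm\|_{L^\infty}.
\]
Let $\omega(k)\approx\br k$ be the dispersion relation of light in the plasma, defined in Lemma \ref{lem:pole}, and let $D=-i\nabla_x$.

\begin{theorem}\label{thm1}
Fix $\mu$, $R_0$, $f_*$ and $n_0\in\mathbb N$. There are $N$ and $\ep_0>0$ such that, if $\ep\le\ep_0$, then \eqref{VM}, \eqref{data} has a unique global smooth solution. For $t\ge0$ and $|\alpha|\le n_0$,
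\begin{equation}\label{decay}
\|\partial_x^\alpha(E,B)(t)\|_{L^\infty}\les\ep\br t^{-3/2}.
\end{equation}
Moreover $(E,B)=(E_{KG},B_{KG})+(E_{LD},B_{LD})$, where:
\begin{itemize}
\item the \textbf{Klein--Gordon part} is a free wave: for some $u_\infty\in H^{n_0+1}(\R^3;\mathbb C^3)$,
\[
(E_{KG},B_{KG})=(-\partial_t,\nabla\times)\Re e^{it\omega(D)}u_\infty;
\]
\item the \textbf{Landau-damped part} satisfies, for $|\alpha|\le n_0$,
\[
|\partial_x^\alpha E_{LD}|\les\ep\br t^{-19/10},\qquad
|\partial_x^\alpha B_{LD}|\les\ep\br t^{-19/10}+\frac{\ep\br t^{-3/2-1/50}}{(1+|x|/\br t^{1/3})^2}.
\]
\end{itemize}
\end{theorem}

The distribution functions decompose in the same way.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1}, $F_\pm=\mu\pm F_{KG}+F_{LD,\pm}$, where
\[
F_{KG}=\varphi'(\br p)\Re\frac{\omega(D)}{\omega(D)+v\cdot D}\,v\cdot e^{it\omega(D)}u_\infty,\qquad
\|F_{LD,\pm}(t)\|_{L^\infty_xL^1_p}\les\br t^{-9/5}.
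\]
There are bounded continuous functions $F^\infty_\pm$ such that
\[
\sup_{x,p}|F_\pm(t,x+tv,p)-F_\pm^\infty(x,p)|\les\ep\br t^{-1/6}.
\]
\end{theorem}

\begin{remark}
The rate in \eqref{decay} is optimal. If $u_\infty\neq0$, then $E_{KG}$ keeps a fixed amount of $L^2$ mass in a ball of radius $O(t)$. When $f_*=0$, the proof gives $u_\infty=u(0)+O(\ep^2)$, where $u(0)$ is an explicit nonzero linear function of the data. We do not claim that the other exponents are optimal.
\end{remark}

\begin{remark}
No stability condition is imposed on $\mu+f_*$, which may contain beams or strong anisotropy. The threshold $\ep_0$ and the implicit constants depend on $f_*$.
\end{remark}

\begin{remark}
We do not prove stability under general perturbations. The symmetry \eqref{sym} removes the Langmuir waves, whose resonance with fast particles is not addressed here. It also provides a cancellation used in Lemma \ref{lem:T}.
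\end{remark}

The proof has four parts. We first split the field into a wave and a slow remainder, and bound both pointwise in terms of moments of $F_\pm$ (Sections \ref{s2} and \ref{s3}). The spectral facts needed are essentially those of \cite{HNRVM}; we prove the versions that we use. Next we remove the wave from the equations of motion by the oscillation-center transformation of plasma physics \cite{CK}. The lingering magnetic force is then integrable along trajectories, because it is proportional to the speed at which a particle leaves it. We parametrize trajectories by their two endpoints, a variant of the straightening used in \cite{BD,HNR21,N} (Section \ref{s4}). All these steps lose derivatives. We recover them by showing that frequencies above $t^\delta$ are negligible, using a paralinearization in the spirit of Bony \cite{Bony} and the nonresonance of light and particles found by Glassey and Strauss \cite{GS86} (Section \ref{s5}). Finally we estimate the moments (Section \ref{s6}).

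\subsection{Notation}

Write $L=\partial_t+v\cdot\nabla_x$ and $K=E+v\times B$. The inverse of $p\mapsto v$ is $w\mapsto p_w=w/\sqrt{1-|w|^2}$, and $dw=\br p^{-5}dp$. Integrals in $w$ are over the unit ball. The smooth multiplier $P_{\le\lambda}$ has symbol $1$ on $|k|\le\lambda$ and $0$ on $|k|\ge2\lambda$, and $\mathbf 1_{\ge\lambda}$ is the sharp cutoff to $|k|\geq\lambda$. We use the weights
\[
\varrho(t,x)=\br t^{1/3}+|x|,\qquad \rr=\varrho^{-2}\br{x/\br t}^{-9/5},\qquad\cc=\br{x/\br t}^{-4}.
\]
Note that $\br t^{-2}\cc\les\rr\le\br t^{-2/3}$. Each weight changes by at most a factor $C\br{x-y}^4$ between $x$ and $y$.

\emph{Parameters.} Put $a=1/100$. Let $\ell$ be a large absolute integer, which bounds the number of derivatives lost in any one step, and put $\delta=a/(6\ell)$. We then choose, in this order, $n\geq n_0$ large, $c>0$ small, $c'>0$ much smaller, and $N$ large. The notation $X\lea Y$ means $X\les\br t^{Cc'}Y$ with $C$ depending only on $n$. We may assume that $Cc\le\delta/10$ and $Cc'\le c/100$ for each of the finitely many such $C$ that occur. A bound \emph{decays in $p$} if it holds with an extra factor $\br p^{-M}$, where $M$ can be made as large as needed by increasing $N$.

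\emph{Moments.} Let $\cW$ be the Hilbert space with norm $\|\br p^{-2n-20}\chi\|_{H^{n+4}}$, and set
\[
|f|_*(x)=\sup_{\|\chi\|_\cW\le1}\Big|\int\chi(p)f(x,p)\,dp\Big|.
\]

\emph{Multipliers.} A symbol $m(k,p)$ is \emph{tame} if
\[
|\partial_k^\alpha\partial_p^\beta m|\les_{\alpha,\beta}\br k^{C_\alpha}\min(\br k,\br p)^{2|\beta|}.
\]
After a fixed power of $1-\Delta$ is moved onto the argument, the kernel of $m(D,p)$ is $O(\br x^{-10})$, also as a $\cW$-valued function. Hence tame multipliers preserve pointwise bounds by $\rr$ and $\cc$, with a loss of derivatives independent of $n$. Derivatives in $p$ cost only powers of $\br p$. Any fixed number of them can instead be bounded uniformly in $p$, at a fixed further loss. The same applies to bilinear symbols $m(k_1,k_2,p)$.

\section{Decomposition of the electromagnetic field}\label{s2}

We use the standard local theory, which follows from weighted Sobolev energy estimates (see \cite{Degond,Glassey}); the background only adds the source $E\cdot\nabla\mu$. There is a unique smooth solution, Schwartz in $p$, and it continues as long as $\|(E,B)\|_{W^{1,\infty}}$ stays bounded. It equals the equilibrium outside the \emph{cone} $|x|\le t+R_0$, and it satisfies \eqref{sym} by uniqueness. On any fixed interval $[0,T_0]$, for $\ep$ small, it differs from $(F_*,F_*,0,0)$ by at most $C(T_0)\ep$ in a norm with $N/2$ derivatives and weights.

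\subsection{The dispersion function}

Put $A=A_{in}-\int_0^tE\,ds$. Then $B=\nabla\times A$ and $(\partial_t^2-\Delta)A=j$. Define the linear response $f_L$ by
\[
Lf_L=2\varphi'\,v\cdot\partial_tA,\qquad f_L(0)=2\varphi'\,v\cdot A_{in},
\]
where $\varphi'=\varphi'(\br p)$. Set
\[
f=F_+-F_--f_L,\quad g=F_++F_--2F_*,\quad g_*=2(F_*-\mu),\quad J=\int vf\,dp.
\]
These functions are supported in the cone, and
\begin{equation}\label{feq}
Lf=-\nabla_p\cdot\big(K(g+g_*)\big).
\end{equation}

Let $\kappa(\xi)\,d\xi$ be the image of the measure $-2\varphi'v_1^2\,dp$ under $p\mapsto v_3$. By \eqref{mu}, $\kappa$ is even and smooth on $\R$, positive on an interval $(-\upsilon,\upsilon)$ with $0<\upsilon\le1$, and zero elsewhere. Since $\nabla\cdot A=0$, the Fourier--Laplace transform of the equation for $A$ is
\[
\mathcal L\widetilde A=\widetilde J+\lambda\widehat A_{in}-\widehat E_{in},\qquad
\mathcal L(\lambda,k)=\lambda^2+|k|^2+\int\frac{\lambda\,\kappa(\xi)}{\lambda+i|k|\xi}\,d\xi.
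\]
For $\Re\lambda>0$ we have $\Re(\mathcal L/\lambda)>0$, so $\mathcal L\ne0$. Let $G(t,k)$ be the inverse Laplace transform of $1/\mathcal L$. By causality, on the interval of existence,
\begin{equation}\label{Aformula}
A=G*J+\partial_tG\,A_{in}-G\,E_{in},\qquad G*J:=\int_0^tG(t-s,D)J(s)\,ds.
\end{equation}

\subsection{The poles and the continuous spectrum}

\begin{lemma}\label{lem:pole}
For $k\neq0$, the only zeros of $\mathcal L$ in $\Re\lambda\ge0$ are two simple zeros $\pm i\omega(k)$. The function $\omega$ is smooth on $\R^3$, its derivatives are polynomially bounded, and
\[
\omega^2-|k|^2\approx1,\qquad|\nabla\omega|<1,\qquad\nabla^2\omega\gtrsim\br k^{-5}\,\mathrm{Id}.
\]
Furthermore $G=Z\omega^{-1}\sin(\omega t)+G_c$, where $Z(k)\in(0,1]$ is tame, $G_c(0,k)=0$, and for all $i,\alpha,M$,
\begin{equation}\label{Gc}
|k|^{|\alpha|}|\partial_t^i\partial_k^\alpha G_c|\les
\begin{cases}|k|^{1-a}\br t^{-i}\br{|k|^3t}^{-M},&|k|\le1,\\ |k|^{i-3}\br{kt}^{-M},&|k|\ge1.\end{cases}
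\end{equation}
\end{lemma}

\begin{proof}
Let $h(s)=\int\kappa(\xi)(1-s\xi)^{-1}d\xi$. It is even and positive, and it increases on $[0,1]$. It is smooth on $[-1,1]$ because $\kappa$ vanishes to infinite order at $\pm1$. For $\tau\ge|k|$,
\[
\mathcal L(i\tau,k)=|k|^2-\tau^2+h(|k|/\tau).
\]
This is decreasing in $\tau$ and positive at $\tau=|k|$. So it has exactly one zero $\omega$, and $\omega^2-|k|^2\approx1$. With $s=|k|/\omega$, the residues give $Z^{-1}=1+sh'(s)/(2\omega^2)\ge1$. Smoothness and the polynomial bounds follow from the implicit function theorem.

For convexity we use $s\in[0,1)$ as parameter. Then $\omega=1/q$ and $|k|=s/q$, where $q=\sqrt{(1-s^2)/h}$. The Cauchy--Schwarz inequality gives $hh''\ge2h'^2$, so $1/h$ is concave. For positive functions $\alpha,\beta$ one has $(\sqrt{\alpha\beta})''\le(\alpha''\beta+\alpha\beta'')/(2\sqrt{\alpha\beta})$. Hence $q''\le-1/(hq)$, and $q(0)\le q-sq'\les1/q$. Therefore
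\[
\frac{d^2\omega}{d|k|^2}=\frac{-q^3q''}{(q-sq')^3}\gtrsim\omega^{-5}.
\]
This gives the bound on the Hessian. Since $\omega/|k|\to1$, it also gives $|\nabla\omega|<1$.

For $|\xi|\le1$ the Plemelj formula gives
\[
\mathcal L(i|k|\xi,k)=|k|^2(1-\xi^2)+\Pi(\xi),\qquad\Pi(\xi)=\xi\,\mathrm{p.v.}\!\int\frac{\kappa(\xi')}{\xi+\xi'}d\xi'+i\pi\xi\kappa(\xi).
\]
The function $\Pi$ is smooth. It equals $i\pi\kappa(0)\xi+O(\xi^2)$ near $0$, is nonreal for $0<|\xi|<\upsilon$, and is positive for $\upsilon\le|\xi|\le1$. Consequently $|\mathcal L|\gtrsim|\xi|+|k|^2(1-\xi^2)$. Moving the Bromwich contour to the imaginary axis gives the stated form of $G$, with
\[
G_c(t,k)=|k|\int\gamma(\xi,|k|)\sin(|k|\xi t)\,d\xi,\qquad\gamma=\frac{\xi\kappa}{|\mathcal L|^2}=-\frac1\pi\operatorname{Im}\frac1{\mathcal L}.
\]
Here $\gamma$ is smooth in $\xi$ and supported in $[-1,1]$. The derivative $\partial_\xi^j(|k|\partial_{|k|})^l\gamma$ is $O((|\xi|+|k|^2)^{-1-j})$ for $|k|\le1$. It is $O(|k|^{-4})$ for $|k|\ge1$, again because $\kappa$ is flat at $\pm1$. On the sine, $t\partial_t$ and $|k|\partial_{|k|}$ both act as $\xi\partial_\xi$. Integration by parts in $\xi$ now gives \eqref{Gc}, where $|k|^{-a}$ absorbs a logarithm.
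\end{proof}

Light waves do not resonate with particles:
\begin{equation}\label{nonres}
\Omega(k,p):=\omega(k)+k\cdot v\gtrsim\br k\min(\br k,\br p)^{-2}.
\end{equation}
In particular $1/\Omega$ and $1/(\Omega(k_1,p)+\Omega(k_2,p))$ are tame.

\subsection{Extraction of the Klein--Gordon wave}

The contribution of the poles to \eqref{Aformula} is $\Re U$, where
\[
(\partial_t-i\omega)U=-iZ\omega^{-1}J,\qquad U(0)=ZA_{in}+iZ\omega^{-1}E_{in}.
\]
Part of $U$ merely follows the particles, and we subtract it. Let $b=Zv/(\omega\Omega)$ and $u=U-\int b(D,p)f\,dp$. By \eqref{feq},
\begin{equation}\label{ueq}
(\partial_t-i\omega)u=-\cN,\qquad\cN=\sum_i\int\partial_{p_i}b(D,p)\big[K_i(g+g_*)\big]\,dp.
\end{equation}
We obtain
\begin{equation}\label{split}
A=\Re u+A_r,\qquad A_r=\Re\int b(D,p)f\,dp+G_c*J+\partial_tG_cA_{in}-G_cE_{in}.
\end{equation}
The symbol $b$ is tame, and $\|b(k,\cdot)\|_\cW+\|\nabla_pb(k,\cdot)\|_\cW\les\br k^{-2}$ by \eqref{nonres}. The fields $u$, $\cN$ and $A_r$ have the same symmetry as $A$.

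Let $\ep_1=C_1\ep$, where $C_1\geq1$ is chosen at the end and $\ep_1$ is small. We make the \emph{bootstrap assumption} that, on $[0,T_*]$ and for $|\alpha|\le n$,
\begin{equation}\label{boot}
|\partial_x^\alpha(E,B)|\le\ep_1\br t^{-3/2},\qquad|\partial_x^\alpha f|_*\le\ep_1\br t^{-8/5}\rr,\qquad|\partial_x^\alpha g|_*\le\ep_1\br t^{-1+a}\rr.
\end{equation}
Until Section \ref{s62}, implicit constants do not depend on $C_1$ or $T_*$.

\section{Field estimates}\label{s3}

Let $\Gamma=x+t\nabla\omega(D)=e^{it\omega}xe^{-it\omega}$.

\begin{proposition}\label{prop:field}
Let $n\le m\le n+3\ell$. Suppose that \eqref{boot} holds for $|\alpha|\le m$, with the right sides multiplied by $C\br t^{a/2}$. Then, for $|\alpha|\le m-\ell$ and $j=0,1,2$,
\begin{gather}
|\partial_x^\alpha u|\les\ep_1\br t^{-3/2}\cc,\qquad|\partial_x^\alpha\Gamma u|\les\ep_1\br t^{-1+2a},\qquad|\partial_x^\alpha\cN|\les\ep_1\br t^{-5/2+2a}\rr,\label{wave}\\
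|\partial_x^\alpha\nabla^jA_r|\les\ep_1\br t^{-1/2-j/3-2a}\rr,\qquad|\partial_x^\alpha\partial_tA_r|\les\ep_1\br t^{-3/2-2a}\rr.\label{slow}
\end{gather}
\end{proposition}

We omit $\partial_x^\alpha$ from the notation in the proof.

\subsection{Dispersive estimates}

The moments of $g_*$ are $O(\br t^{-3})$. Hence $|K(g+g_*)|_*\les\ep_1\br t^{-5/2+2a}\rr$, with support in the cone. This gives the bound on $\cN$.

Apply stationary phase on unit balls in $k$, using Lemma \ref{lem:pole}, and integrate by parts where $|x|\ge2t$. After a fixed loss of derivatives, the kernel of $e^{it\omega}$ times a tame multiplier is then $O(\br t^{-3/2}\br{x/\br t}^{-10})$. The integral of $|y|^{-2}$ over any ball of radius $r$ is $O(r)$. Thus, for $s\le t$,
\begin{equation}\label{duh}
|e^{i(t-s)\omega}\cN(s)|\les\ep_1\br s^{-5/2+2a}\br{t-s}^{-3/2}\min(\br s,\br{t-s})\,\cc(t,x).
\end{equation}
For $s\ge t$ the same holds without the factor $\cc$. Integrating over $s\in[0,t]$ and adding the free evolution of $u(0)$ gives the bound on $u$. Applying $\Gamma$ replaces $\cN(s)$ by $(x+s\nabla\omega)\cN(s)$. This costs a factor $\br s$ in \eqref{duh} and gives the bound on $\Gamma u$.

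\subsection{Landau damping estimates}

The first term of $A_r$ in \eqref{split} is $O(\ep_1\br t^{-8/5+a/2}\rr)$. By \eqref{feq}, so is its time derivative.

Decompose $G_c=\sum_\nu G_\nu$ into dyadic pieces $|k|\approx\nu\le1$. The piece $\nu=1$ contains all high frequencies, and for it we move a fixed number of derivatives onto the source. By \eqref{Gc}, the kernels satisfy
\[
|\partial_t^i\nabla^jG_\nu|\les\nu^{1+j-a}\br t^{-i}\br{\nu^3t}^{-3}\psi_\nu(x),\qquad\psi_\nu=\nu^3\br{\nu x}^{-10}.
\]
Put $r=\nu^{-1}+|x|$. Splitting the convolution integral at $|y|=r/2$ gives
\[
\psi_\nu*\rr(s)\les\big(1+(\nu\br s)^{-4/5}\big)\big(\br s^{1/3}+r\big)^{-2}\br{r/\br s}^{-9/5}.
\]
Let $\gamma_\nu=1+(\nu\br t)^{-4/5}$. For $t/2\le s\le t$, the right side is $O(\gamma_\nu\rr(t,x))$. For the earlier times we use $r\gtrsim\varrho\br{\nu^3t}^{-1/3}$ to get
\[
\int_0^t\br s^{-8/5}\psi_\nu*\rr(s)\,ds\les\gamma_\nu\min(r,\br t)^{-3/5}r^{-2}\br{r/\br t}^{-9/5}\les\gamma_\nu\br{\nu^3t}\br t^{-1/5}\rr.
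\]
Consequently
\begin{align*}
|\nabla^jG_\nu*J|&\les\ep_1\br t^{a/2}\gamma_\nu\nu^{1+j-a}\big[\br t^{-1/5}\br{\nu^3t}^{-2}+\br t^{-3/5}\br{\nu^3t}^{-1}\big]\rr,\\
|\partial_tG_\nu*J|&\les\ep_1\br t^{a/2}\gamma_\nu\nu^{1-a}\big[\br t^{-6/5}\br{\nu^3t}^{-2}+\br t^{-8/5}\log(2+t)\big]\rr.
\end{align*}
The data terms behave like a source at $s=0$ and obey the same bounds. The sums over $\nu$ are $O(\ep_1\br t^{-8/15-j/3+a}\rr)$ and $O(\ep_1\br t^{-23/15+a}\rr)$. Since $3a<1/30$, this proves \eqref{slow} and Proposition \ref{prop:field}.\qed

\section{Estimates on the characteristics}\label{s4}

We need the results of this section both for the true field and for its frequency truncations. Let $\Lambda\ge1$. We call $A=\Re u+A_r$ \emph{$(m,\Lambda)$-admissible} if $(\partial_t-i\omega)u=-\cN$ and \eqref{wave}--\eqref{slow} hold for $|\alpha|\le m+\ell$, with an extra factor $\Lambda^{(|\alpha|-\ell)_+}$. Throughout this section $A$ is admissible, $m\ge3$ is bounded in terms of $n$, and $F_\pm$ solve the Vlasov equations in the field of $A$ with the data \eqref{data}.

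For a function of $(t,x,p)$, we write $\theta=\cO(\mathfrak w)$ if
\[
|\partial_{x,p}^\alpha\theta|\les\ep_1\br p^{C}\Lambda^{(|\alpha|-2)_+}\,\mathfrak w\quad\text{for }|\alpha|\le m,\qquad\text{with $C=0$ for }|\alpha|\le2.
\]
By the Leibniz and chain rules, such bounds are stable under products, and under composition with maps $\mathrm{id}+\cO(1)$ and their inverses. We also write $\tn=(\nabla_x,\br t^{-1}\nabla_p)$.

\subsection{Removing the wave}

A particle of charge $\eta$ has canonical coordinates $(x,P)=(x,p+\eta A)$ and Hamiltonian $H=\br{P-\eta A}$. We allow $\eta\in[-1,1]$, and use the bracket $\{\theta,\theta'\}=\nabla_x\theta\cdot\nabla_P\theta'-\nabla_P\theta\cdot\nabla_x\theta'$.

\begin{lemma}\label{lem:NF}
There is a symplectic map $\Phi_t=\mathrm{id}+\cO(\br t^{-3/2}\cc)$ such that the coordinates
\[
\mathbf z=(X,P)=\Phi_t^{-1}(x,p+\eta A)
\]
evolve under the Hamiltonian
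\[
\br P+\Psi=\br{P-\eta A_r}+\eta^2Q+R_\eta.
\]
Here $Q$ does not depend on $\eta$, and
\[
Q=\cO(\br t^{-3}\cc),\qquad\nabla_xQ=\cO(\br t^{-7/2+2a}\cc),\qquad R_\eta=\cO(\br t^{-2}\rr).
\]
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the time-one flow of $S=\eta S_1+\eta^2S_2$ at fixed $t$, and let $\Phi^\vartheta_t$ be the flow at time $\vartheta$. The new Hamiltonian is
\[
H\circ\Phi_t-\int_0^1\partial_tS\circ\Phi_t^\vartheta\,d\vartheta.
\]
Expand $\br{P-\eta\Re u}=\br P+\eta H_1+\eta^2H_2+\cdots$, so that $H_1=-v\cdot\Re u$. Take $S_1=\Re\big(i\Omega(D,P)^{-1}v\cdot u\big)$. Then
\[
R^{(1)}:=H_1-LS_1=\Re(i\Omega^{-1}v\cdot\cN)=\cO(\br t^{-2}\rr).
\]
Next write
\[
H_2+\tfrac12\{H_1,S_1\}=\Re\mathcal B_2(u,u)+\mathcal B_0(u,\bar u),
\]
where $\mathcal B_2$ and $\mathcal B_0$ are tame bilinear multipliers. Define $S_2$ by dividing the symbol of $\mathcal B_2$ by $i(\Omega(k_1,P)+\Omega(k_2,P))$. Then $LS_2=\Re\mathcal B_2(u,u)$, up to terms containing $\cN$. Put $Q=\mathcal B_0(u,\bar u)$.

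If $A_r=0$, Taylor's formula gives the new Hamiltonian
\[
\br P+\eta R^{(1)}+\eta^2\big(H_2+\{H_1,S_1\}-\tfrac12\{LS_1,S_1\}-LS_2\big)+\text{cubic terms}.
\]
This equals $\br P+\eta^2Q+\cO(\br t^{-2}\rr)$. Restoring $A_r$ adds
\[
\big(\br{P-\eta A}-\br{P-\eta\Re u}\big)\circ\Phi_t=\br{P-\eta A_r}-\br P+\cO(\br t^{-3/2}\br t^{-1/2}\rr).
\]

It remains to prove the gain for $\nabla_xQ$. The function $Q$ is an integral of $e^{i(k_1-k_2)\cdot x}\,\hat u(k_1)\overline{\hat u(k_2)}$ against a tame symbol. By Lemma \ref{lem:pole},
\[
k_1-k_2=\mathsf M(k_1,k_2)\big(\nabla\omega(k_1)-\nabla\omega(k_2)\big)
\]
with $\mathsf M$ tame. Moreover
\[
t\big(\nabla\omega(k_1)-\nabla\omega(k_2)\big)\hat u\,\overline{\hat u}=\widehat{\Gamma u}\,\overline{\hat u}-\hat u\,\overline{\widehat{\Gamma u}}-i(\nabla_{k_1}+\nabla_{k_2})\big(\hat u\,\overline{\hat u}\big).
\]
The last derivative annihilates the exponential, so integration by parts moves it onto the symbol. Thus $t\nabla_xQ$ is a sum of tame bilinear expressions in $u$ and one of $u$, $\Gamma u$. Now apply \eqref{wave}.
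\end{proof}

Since $\Psi=-\eta v\cdot A_r+\cO(\br t^{-7/3})$, the lemma and \eqref{slow} give
\begin{gather}
\nabla_x^j\Psi=\cO(\br t^{-1/2-j/3}\rr)\quad(j=0,1,2),\qquad\text{in particular }\Psi=\cO(\br t^{-7/6}),\label{Psi1}\\
|\tn^j\Psi|\les\ep_1\br P^C\Lambda^{(j-2)_+}\br t^{-5/6}\big(|v(P)|\varrho^{-2}+\br t^{-4/3}\big)\quad(1\le j\le m),\label{Psi2}
\end{gather}
with $C=0$ for $j\le2$. Also $\mathbf z-(x,p)=\cO(\br t^{-7/6})$.

\subsection{The backward flow}

Let $z(s)=(x(s),p(s))$, $s\le t$, be the characteristic with $z(t)=(x,p)$, and let $\mathbf z(s)=(X(s),P(s))$ be its new coordinates.

\begin{lemma}\label{lem:flow}
For $0\le j\le m-1$,
\begin{equation}\label{flow}
\big|\tn^j\big(x(s)-x+(t-s)v\big)\big|+\br s\big|\tn^j(p(s)-p)\big|\les\ep_1\br p^C\Lambda^{(j-1)_+}\br s^{-1/6},
\end{equation}
with $C=0$ for $j\le1$. Also $|\nabla_p\mathbf z(s)|+|\nabla_pz(s)|\les1+t-s$. Finally, with decay in $p$,
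\begin{equation}\label{Fcrude}
|\tn^j(F_\pm-F_*)|\les\ep_1\Lambda^j\br{x/\br t}^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be a dyadic time interval on which $\br\tau\approx R$. We claim that
\begin{equation}\label{xray}
\int_I|v(P)|\,\varrho(\tau,X)^{-2}\,d\tau\les R^{-1/3}.
\end{equation}
Let $v_0$ be one value of $v(P)$ on $I$. By \eqref{Psi2}, $|\dot P|\les\ep_1(R^{-3/2}|v|+R^{-13/6})$. Hence, on $I$,
\[
|v(P)-v_0|+|\dot X-v_0|\les\ep_1\big(R^{-1/2}|v_0|+R^{-7/6}\big).
\]
If $|v_0|\le R^{-2/3}$, the claim follows from $\varrho\gtrsim R^{1/3}$. Otherwise $X\cdot v_0/|v_0|$ increases at speed at least $|v_0|/2$, and we take it as the variable of integration.

Let $Y(s)=X(s)-X(t)+(t-s)v(P(t))$ and $\Theta(s)=P(s)-P(t)$. Then
\[
\Theta(s)=\int_s^t\nabla_x\Psi\,d\tau,\qquad Y(s)=-\int_s^t\big[v(P(t)+\Theta)-v(P(t))+\nabla_P\Psi\big]\,d\tau.
\]
By \eqref{Psi1}, \eqref{Psi2} and \eqref{xray},
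\[
|\Theta(s)|\les\ep_1\br s^{-7/6},\qquad|Y(s)|\les\ep_1\int_s^t\br\tau^{-7/6}d\tau.
\]
Apply $\tn^j$ with respect to $\mathbf z(t)$, and use the chain rule in the variables $(X,\br\tau P)$. The terms of highest order involve at most two derivatives of $\Psi$. They are therefore absorbed for small $\ep_1$, uniformly in $p$ and $\Lambda$. By induction, $\tn^j\Theta$ and $\tn^jY$ satisfy the last display with the extra factor $\br p^C\Lambda^{j-1}$. In particular
\[
|\nabla_{P}Y(s)|\les\br t\int_s^t\br\tau^{-7/6}d\tau\les t-s.
\]
Changing coordinates at the times $s$ and $t$ gives the bounds on the flow.

For \eqref{Fcrude}, use $F_\pm(t,x,p)=F_\pm(0,z(0))$ and \eqref{flow}. The terms with $f_*$ and $f^{in}_\pm$ are supported in the cone. The remaining term is
\[
\mu(p(0))-\mu(p)=\mp\int_0^t(E\cdot\nabla\mu)(s,z(s))\,ds,
\]
and $E=\cO(\br s^{-3/2}\br{x/\br s}^{-3})$.
\end{proof}

\subsection{Trajectories with prescribed endpoints}

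Given $(t,x)$ and $|w|<1$, write $y(\tau)=x-(t-\tau)w$. The derivative $\cD=\nabla_x+t^{-1}\nabla_w$ satisfies $\cD y(\tau)=(\tau/t)\,\mathrm{Id}$, which is small at early times. For $1\le s\le t$ and $j\ge0$, put
\[
d_j=s^{-7/6}\Big(\frac st\Big)^j+\int_s^t\frac{\min(\tau-s,t-\tau)+\tau^{1/3}}{\tau^{7/6}\,\varrho(\tau,y(\tau))^2}\Big(\frac\tau t\Big)^j\,d\tau.
\]

\begin{lemma}\label{lem:two}
Let $t$ be large, $t^c\le s\le t-1$ and $|p_w|\le3t^{c'}$. There is a characteristic, depending smoothly on $(x,w)$, with $x(t)=x$ and $x(s)=y(s)$. Every characteristic with $x(t)=x$ and $|p(t)|\le2t^{c'}$ arises in this way from exactly one $w$. The quantity
\[
q=\Big(p(t)-p_w,\ \nabla_w\big(p(t)-p_w\big),\ p(s)-p_w,\ \mathbf z(s)-(y(s),p_w)\Big)
\]
satisfies
\[
|q|\lea\ep_1\min(s^{-1/6},d_0),\qquad|p(t)-p_w|\lea\ep_1d_1.
\]
If $(m,\Lambda)=(n+3,1)$, then also $|\cD^\alpha q|\lea\ep_1\min(s^{-1/6},d_1)$ for $1\le|\alpha|\le n$.
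\end{lemma}

\begin{proof}
\emph{Step 1: existence.} Write $X=y+Y$, $P=p_w+\Theta$ and $V=v'(p_w)$, so that $|V^{-1}|\lea1$. The problem is
\begin{equation}\label{bvp}
\dot Y=V\Theta+a_1,\qquad\dot\Theta=a_2,\qquad Y(s)=b_s,\quad Y(t)=b_t,
\end{equation}
where
\[
a_1=v(p_w+\Theta)-w-V\Theta+\nabla_P\Psi,\qquad a_2=-\nabla_x\Psi,
\]
and $b_\tau=\cO(\tau^{-3/2})$ is the position component of $\mathbf z-\Phi_\tau(\mathbf z)$. For given $a_1,a_2,b$, the solution of \eqref{bvp} is
\begin{equation}\label{Theta}
\Theta(\tau)=\frac{V^{-1}}{t-s}\Big(b_t-b_s-\int_s^ta_1\Big)+\int_s^\tau\frac{\tau'-s}{t-s}\,a_2\,d\tau'-\int_\tau^t\frac{t-\tau'}{t-s}\,a_2\,d\tau',
\end{equation}
and $Y$ follows by integration. Let $i\in\{0,1\}$. Suppose that $|a_1(\tau)|,|b_\tau|\le\tau^{i-7/6}$, and that $\int_{\tau\approx R}|a_2|\le R^{i-7/6}$ for all dyadic $R$. We use $\frac{\tau-s}{t-s}\le\frac\tau t$ and $\frac1{t-s}\les\frac st$. Then \eqref{Theta} gives $|\Theta|\lea s^{-1/6}/t+\tau^{-7/6}$ for $i=0$, and $|\Theta|\lea s^{-1/6}$ for $i=1$. In both cases
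\begin{equation}\label{lin}
|Y|+\tau|\dot Y|+\tau|\Theta|\lea s^{-1/6}\tau^i.
\end{equation}

On the ball $\sup(|Y|+\tau|\Theta|)\le1$, the bound \eqref{xray} holds, because $|v(P)|\le|w|+1/\tau$ and $|X-y|\le1$. By \eqref{Psi1}, \eqref{Psi2} and \eqref{lin} with $i=0$, solving \eqref{bvp} is a contraction on this ball. Here we used $s\ge t^c$ and $c'\ll c$. The fixed point satisfies $|Y|+\tau|\Theta|\lea\ep_1s^{-1/6}$.

Conversely, take a characteristic with $|p(t)|\le2t^{c'}$, and let $w=(x-x(s))/(t-s)$. By \eqref{flow}, $|p(\tau)-p(t)|\les\tau^{-7/6}$. Hence $|w-v(p(t))|\les s^{-1/6}/t$. So the characteristic lies in the ball, and it is the fixed point.

\emph{Step 2: rough bounds on derivatives.} Let $\dd$ be one of $\cD^\alpha$, $\nabla_w$, $\cD^\alpha\nabla_w$, with $\alpha\ne0$. Let $e_\dd(\tau)$ be $\tau/t$, $t$, $\tau$ respectively. We claim that
\begin{equation}\label{rough}
|\dd Y|+\tau|\dd\dot Y|+\tau|\dd\Theta|\lea\ep_1s^{-1/6}e_\dd(\tau).
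\end{equation}
We have $|\dd y|+\tau|\dd p_w|\lea e_\dd$. When $\dd$ is distributed over several factors, the product of their weights is at most $e_\dd$. Differentiate \eqref{bvp}, and count the terms in which $V$ is differentiated as part of $\dd a_1$. By induction and \eqref{Psi1}, \eqref{Psi2}, \eqref{xray}, the lower order terms satisfy the hypotheses for \eqref{lin} with $\tau^i$ replaced by $\ep_1t^{Cc'}e_\dd$. The highest order terms are absorbed as in Step 1. This proves \eqref{rough}, and with it all the bounds by $s^{-1/6}$.

Each term of $\dd a_1$ that does not come from $\Psi$ contains at least two factors among $\Theta$ and the derivatives of $\Theta$ and $p_w$, one of which involves $\Theta$. So these terms are
\begin{equation}\label{vterm}
\lea\ep_1s^{-1/6}\tau^{-2}e_\dd.
\end{equation}

\emph{Step 3: refined bounds.} Put $j=0$ if $\alpha=0$, and $j=1$ otherwise. By \eqref{Psi1} and \eqref{rough},
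\[
|\cD^\alpha a_1|+|\cD^\alpha b_\tau|\lea\ep_1\tau^{-7/6}(\tau/t)^j,\qquad|\cD^\alpha a_2|\lea\ep_1\tau^{-5/6}\varrho^{-2}(\tau/t)^j.
\]
Thus \eqref{Theta} gives $|\cD^\alpha\Theta(t)|\lea\ep_1d_1$ and $|\cD^\alpha\Theta(s)|\lea\ep_1d_j$.

Now let $\dd=\cD^\alpha\nabla_w$, allowing $\alpha=0$. We have $|\dd Y(t)|=|\dd b_t|\lea t^{-1/2}$. For $\tau\ge t/2$ we integrate $\dd\dot Y$ from $t$, and for $\tau\le t/2$ we use \eqref{rough} directly. This gives
\[
|\dd X|\lea(1+t-\tau)(\tau/t)^j,\qquad|\dd P|\lea(t/\tau)(\tau/t)^j.
\]
In the chain rule exactly one factor carries $\nabla_w$, and every other differentiated factor is $\lea\tau/t$. By \eqref{Psi1} and \eqref{vterm},
\begin{align*}
|\dd a_2|&\lea\ep_1(\tau/t)^j\varrho^{-2}\big[\tau^{-7/6}(1+t-\tau)+\tau^{-5/6}t/\tau\big],\\
|\dd a_1|&\lea\ep_1(\tau/t)^j\big[\tau^{-5/6}\varrho^{-2}(1+t-\tau)+s^{-1/6}t/\tau^2\big],\\
|\dd b_s|+|\dd b_t|&\lea\ep_1(s/t)^js^{-3/2}(t-s).
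\end{align*}
Insert these bounds in \eqref{Theta} at $\tau=t$. We use
\[
\frac{(\tau-s)(t-\tau)}{t-s}\le\min(\tau-s,t-\tau),\qquad\frac{\tau-s}{t-s}\,\frac t\tau\le1,
\]
and obtain $|\dd\Theta(t)|\lea\ep_1d_j$. Finally $p-P=\cO(\tau^{-7/6})$. At $\tau=s$ and $\tau=t$ this difference contributes only terms bounded by the first summand of $d_j$, or of $d_1$ when $\tau=t$.
\end{proof}

\subsection{Averages over lines}

Let $\tilde\rr=\rr\,\br{x/\br t}^{7/10}$ and $\varrho_0=\min(\varrho(t,x),\br t)$. We use the elementary bound
\begin{equation}\label{av0}
\int\varrho(\tau,x'+\sigma w)^{-2}\,dw\les\big(|\sigma|+\varrho(\tau,x')\big)^{-2}.
\end{equation}

\begin{lemma}\label{lem:av}
For $0\le s\le\tau\le t$,
\begin{align}
\int\tilde\rr(s,y(s))\,dw&\les\frac{\br s}{\br t}\,(t-s+\varrho_0)^{-2},\label{av1}\\
\int\frac{\tilde\rr(s,y(s))}{\varrho(\tau,y(\tau))^2}\,dw&\les\frac{\br s}{\br t}\,\varrho_0^{-2}\big(\tau-s+\br\tau^{1/3}\big)^{-2}.\label{av2}
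\end{align}
\end{lemma}

\begin{proof}
We may assume $t\ge2$. For $s\le t/2$, \eqref{av1} follows from $\|\tilde\rr(s)\|_{L^1}\les\br s$. For $s\ge t/2$ it follows from \eqref{av0}. Since $\varrho(\tau,\cdot)\ge\br\tau^{1/3}$, it remains to prove \eqref{av2} with $(\tau-s)^{-2}$ as its last factor.

For $\beta\in[0,1]$, $\xi\in\R^3$ and $r,l>0$,
\begin{equation}\label{conv}
\int|y|^{-2}\br{y/l}^{-11/10}\big(r+|\beta y+\xi|\big)^{-2}\,dy\les l\,(r+|\xi|)^{-2}.
\end{equation}
This is clear if $|\xi|\le r$, and also for the region $|\beta y+\xi|\ge|\xi|/2$. In the remaining region $|y|\approx l':=|\xi|/\beta$, and the integral is $O(l'\br{l'/l}^{-11/10}|\xi|^{-2})$.

Use $y=y(s)$ as the variable. Then $dw=(t-s)^{-3}dy$, and $y(\tau)=\beta y+\xi$ with $\xi=\frac{\tau-s}{t-s}x$. With $r=\br\tau^{1/3}$ we have
\[
r+|\xi|\gtrsim\frac{\tau-s}{t-s}\,\varrho(t,x).
\]
If $s\le t/2$, apply \eqref{conv} with $l=\br s$. If $s\ge t/2$ and $t-s\ge|x|/2$, then $|y|\le3(t-s)$, and we apply it with $l=t-s$. In the remaining case both values of $\varrho$ are comparable to $\varrho(t,x)$, and $\varrho(t,x)\ge\tau-s$.
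\end{proof}

\subsection{The oscillating equilibrium}

Define
\[
M_\eta(t,x,p)=\varphi\big(\br{P-\eta A_r(t,X)}\big),\qquad h_\pm=F_\pm-M_{\pm1}.
\]
The function $M_\eta$ is the equilibrium as it is shaken by the wave. It equals $\mu$ when $u=0$. The bounds in \eqref{M1}--\eqref{sigma} decay in $p$. We have
\begin{equation}\label{M1}
M_\eta-\mu=\cO(\br t^{-3/2}\cc),\qquad M^{(1)}:=\partial_\eta M_\eta|_{\eta=0}=\varphi'\,v\cdot(\Re u+\nabla_xS_1)=\varphi'\Re\frac\omega\Omega\,v\cdot u.
\end{equation}
Each derivative in $\eta$ brings a factor $u$ or $A_r$. Hence
\begin{equation}\label{M2}
M_{\pm1}-\mu\mp M^{(1)}=\cO(\br t^{-1}\rr)\ \text{ and }\ \cO(\br t^{-7/3}),\qquad M_1-M_{-1}-2M^{(1)}=\cO(\br t^{-2}\rr).
\end{equation}

Along characteristics, $\frac d{ds}h_\eta=\sigma_\eta(s,\mathbf z(s))$. With $H_r=\br{P-\eta A_r}$, the source is
\[
\sigma_\eta=-\varphi'(H_r)\big(\partial_tH_r+\{H_r,Q+R_\eta\}\big),\qquad\eta=\pm1.
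\]
By Lemma \ref{lem:NF} and \eqref{slow},
\begin{equation}\label{sigma}
\begin{gathered}
\sigma_\eta=\varphi'\,v\cdot\big(\eta\,\partial_tA_r+\nabla_x(Q+R_\eta)\big)+\sigma'_\eta,\\
\sigma_\eta=\cO(\br t^{-3/2+2a}\rr),\qquad\sigma_\eta'=\cO(\br t^{-8/3+2a}\rr).
\end{gathered}
\end{equation}
The magnetic field $\nabla\times A_r$ does not appear at first order, since it does no work. For the true field we also put $h_L=f_L/2-M^{(1)}$. From $LS_1=H_1-R^{(1)}$ we get
\begin{equation}\label{hL}
Lh_L=\varphi'\,v\cdot\big(\partial_tA_r+\nabla_xR^{(1)}\big).
\end{equation}

Differentiate the formula for $h_\pm$ along characteristics, and use Lemma \ref{lem:flow}. Up to a factor that decays in $p$, we find that $|\nabla_{x,p}h_\pm|(s,z(s))$ is bounded by
\[
\br t\,\rr(0,x-tv)+\int_0^s(1+t-\tau)\br\tau^{-3/2+2a}\rr(\tau,x-(t-\tau)v)\,d\tau.
\]
By \eqref{av1} and \eqref{M1}, for all $x$ and all $s\le t$,
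\begin{equation}\label{gradF}
\int\br p^{3n+50}\,|\nabla_{x,p}(F_\pm-\mu)|(s,z(s))\,dp\les\br s^{-7/5}.
\end{equation}

\section{High frequencies}\label{s5}

Fix $T\le T_*$. Write $\|\cdot\|$ for the norm of $L^2_x$, or of $L^2_x(\cW')$ for functions of $(x,p)$. Define
\[
\mm(\lambda)=\sup_{t\le T}\big(\|\mathbf 1_{\ge\lambda}f\|+\|\mathbf 1_{\ge\lambda}g\|+\|\mathbf 1_{\ge\lambda}\nabla u\|\big).
\]

\begin{proposition}\label{prop:high}
Under \eqref{boot}, $\mm(\lambda)\les\ep_1\lambda^{-6n/5}$ for $\lambda\ge\br T^\delta$. Consequently the hypothesis of Proposition \ref{prop:field} holds with $m=n+3\ell$, and $A$ is $(n+3,1)$-admissible.
\end{proposition}

\begin{proof}
Define $\vartheta>0$ by $(1+\vartheta)^{3n}=5/4$. We shall prove that
\begin{equation}\label{rec}
\mm(\Lambda^{1+\vartheta})\les\Lambda^{-1/2}\mm(\Lambda)+\ep_1\Lambda^{-3n/2}\qquad\text{for }\Lambda\ge\br T^{4\delta/5}.
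\end{equation}
By \eqref{boot} and Proposition \ref{prop:field} with $m=n$, we have $\mm\les\ep_1$. Iterating \eqref{rec} $3n$ times then gives the first assertion. In proving \eqref{rec} we may assume that $\Lambda$ is large. Put $\mm'=\mm(\Lambda)+\ep_1\Lambda^{-2n}$.

\emph{Step 1: the field.} In $\partial_tA=\Re\partial_tu+\partial_tA_r$, the two occurrences of $\cN$ cancel. So \eqref{split}, \eqref{Gc} and the bound on $b$ give
\begin{equation}\label{EBhigh}
\|\mathbf 1_{\ge\Lambda}(E,B)\|\les\mm'.
\end{equation}
In a product with frequency above $4\Lambda$, one factor has frequency above $\Lambda$. Both $|(E,B)|$ and $|g+g_*|_*$ are $O(\br t^{-3/2})$. Hence
\begin{equation}\label{Nhigh}
\|\mathbf 1_{\ge4\Lambda}\Delta\cN\|\les\br t^{-3/2}\mm',\qquad\|\mathbf 1_{\ge4\Lambda}\nabla u\|+\|\mathbf 1_{\ge4\Lambda}\nabla_{t,x}A_r\|\les\Lambda^{-1}\mm'.
\end{equation}
This proves the part of \eqref{rec} that concerns $u$.

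Split $K=K^\flat+K^\sharp$, where $K^\flat=P_{\le4\Lambda}K$. Let
\[
W=(1-P_{\le4\Lambda})\Re\,\Omega(D,p)^{-1}\big(-\omega u+v\times(D\times u)\big).
\]
By \eqref{ueq}, $K^\sharp=LW+K'$, where $K'$ consists of terms in $\cN$ and $\nabla_{t,x}A_r$. Put
\[
e(t,x)=\sup_p\br p^{-20}\big(|W|+|\nabla_pW|+|K'|+|\nabla_pK'|\big).
\]
By \eqref{nonres}, \eqref{Nhigh} and the Sobolev inequality in $p$,
\begin{equation}\label{e}
\|e(t)\|\les\Lambda^{-1}\mm'.
\end{equation}

\emph{Step 2: linearization.} By Proposition \ref{prop:field} with $m=n$, the potential $P_{\le4\Lambda}A$ is $(m,\Lambda)$-admissible for every $m$. We take $m=\lceil3n/\vartheta\rceil$. For $\eta=\pm1$, let $F^\flat_\eta$ solve the Vlasov equation with force $K^\flat$ and the data \eqref{data}. Let $z(s)$ now denote its characteristics, and put $L^\flat=L+\eta K^\flat\cdot\nabla_p$. Write
\[
F_\eta=F_\eta^\flat+F'_\eta+F''_\eta,
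\]
where $F'_\eta$ and $F''_\eta$ vanish at $t=0$ and solve
\[
L^\flat F_\eta'=-\eta K^\sharp\cdot\nabla_pF^\flat_\eta,\qquad(L+\eta K\cdot\nabla_p)F_\eta''=-\eta K^\sharp\cdot\nabla_pF'_\eta.
\]
Split $f_L=f_L^\flat+f_L^\sharp$ in the same way, with $f_L^\sharp(0)=0$.

By \eqref{Fcrude},
\[
\|\mathbf 1_{\ge\Lambda^{1+\vartheta}}(F^\flat_\eta-F_*)\|\les\ep_1\br T^{3/2}\Lambda^{-\vartheta(m-1)}.
\]
The same bound holds for $f_L^\flat$, to which only the data contribute at these frequencies. By \eqref{boot} and the support of $K$,
\[
|K^\sharp|+|\nabla_{x,p}K^\sharp|\les\ep_1\Lambda^{1-n}\br{x/\br T}^{-3}.
\]
Integrating along characteristics and using Lemma \ref{lem:flow}, we get $\|F_\eta''\|\les\ep_1\br T^{10}\Lambda^{10-2n}$. Since $n\delta$ is large, all these terms are $O(\ep_1\Lambda^{-3n/2})$.

\emph{Step 3: the linear term.} Insert $K^\sharp=L^\flat W-\eta(K^\flat\cdot\nabla_p)W+K'$, and integrate by parts along $z(s)$:
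\begin{equation}\label{Fprime}
\begin{aligned}
-\eta F'_\eta={}&I_\eta+\big[W\cdot\nabla_pF_\eta^\flat\big]_{s=0}^{s=t}\\
&+\int_0^t\Big[K'\cdot\nabla_p(F^\flat_\eta-\mu)-W\cdot L^\flat\nabla_pF^\flat_\eta-\eta\big((K^\flat\cdot\nabla_p)W\big)\cdot\nabla_pF^\flat_\eta\Big]ds,
\end{aligned}
\end{equation}
where $I_\eta=\int_0^t(K'\cdot\nabla\mu)(s,z(s))\,ds$. Differentiating the Vlasov equation gives
\[
|L^\flat\nabla_pF^\flat_\eta|\les|\nabla_xF_\eta^\flat|+\br s^{-3/2}|\nabla_pF^\flat_\eta|.
\]
The flow preserves volume. So the Cauchy--Schwarz inequality gives, for $\theta\ge0$,
\begin{equation}\label{schur}
\Big\|\int\theta(z(s))\,e(s,x(s))\,dp\Big\|^2\le\Big(\sup_x\int\theta(z(s))\,dp\Big)\Big(\sup_y\int\theta(y,p)\,dp\Big)\|e(s)\|^2.
\end{equation}
We bound both suprema by \eqref{gradF}; the second is its case $t=s$. The integrand in \eqref{Fprime} then has norm $O(\br s^{-7/5}\Lambda^{-1}\mm')$, and the boundary terms have norm $O(\Lambda^{-1}\mm')$. Thus
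\[
F'_\eta=-\eta I_\eta+O(\Lambda^{-1}\mm').
\]
In the same way $f_L^\sharp=-2I_0+O(\Lambda^{-1}\mm')$, where $I_0$ is the integral along free trajectories. In $g$ we meet $I_{-1}-I_1$, and in $f$ we meet $2I_0-I_1-I_{-1}$. So it suffices to bound $I_\eta-I_0$.

\emph{Step 4: comparison with free trajectories.} By \eqref{schur}, the times $s\le t^c$ and $s\ge t-1$ contribute $O(\br t^c\Lambda^{-1}\mm')$. So do the momenta $|p|\ge t^{c'}$, and so does everything when $t$ is bounded.

In the remaining region we change variables from $p$ to $w$ by Lemma \ref{lem:two}. Then $K'$ is evaluated at the same position $y(s)$ in $I_\eta$ and in $I_0$, so no $x$-derivative of $K'$ is needed. At fixed $s$, the difference of the integrands has $|\cdot|_*$-norm
\[
\lea\int d_0\,e(s,y(s))\,dw.
\]
By \eqref{av0}, the integral of $d_0$ in $w$ is $O(s^{-7/6}\log t)$, whether $x$ or $y(s)$ is held fixed. Schur's test and \eqref{e} give
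\[
\|I_\eta-I_0\|\les\br T^{\delta/5}\Lambda^{-1}\mm'\le\Lambda^{-1/2}\mm'.
\]
This proves \eqref{rec}.

For the second assertion take $T=t$ and $n<|\alpha|\le n+3\ell$. On frequencies below $\br t^\delta$, the additional derivatives cost at most $\br t^{3\ell\delta}=\br t^{a/2}$ in \eqref{boot}. By the first assertion, \eqref{EBhigh} and Bernstein's inequality, the higher frequencies contribute $O(\ep_1\br t^{-10})$ pointwise. This is acceptable because $f$, $g$, $E$ and $B$ are supported in the cone.
\end{proof}

\section{Damping and scattering for the distribution functions}\label{s6}

From now on the characteristics are those of the true field, and $(m,\Lambda)=(n+3,1)$.

\subsection{Estimates on the moments}

\begin{proposition}\label{prop:mom}
Under \eqref{boot}, for large $t$ and $|\alpha|\le n$,
\[
|\partial_x^\alpha f|_*\les\ep_1t^{-8/5-a}\rr,\qquad|\partial_x^\alpha g|_*\les\ep_1t^{-1+a/2}\rr.
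\]
\end{proposition}

We may assume that $x$ lies in the cone, so that $\rr(t,x)\approx\varrho_0^{-2}$. Fix $\chi$ in the unit ball of $\cW$. By \eqref{Fcrude}, and the corresponding bound for $f_L$, momenta $|p|\ge t^{c'}$ contribute $O(\ep_1t^{-10})$. So we may cut $\chi$ off smoothly to $|p|\le2t^{c'}$. Its derivatives up to order $n+2$ are then $\lea1$.

For a function $\theta$ on phase space, put
\[
T_\eta(s)\theta=\int\chi(p)\,\theta(\mathbf z_\eta(s))\,dp,\qquad T_0(s)\theta=\int\chi(p)\,\theta(x-(t-s)v,p)\,dp.
\]
The next lemma also holds with $z_\eta(s)$ in place of $\mathbf z_\eta(s)$.

\begin{lemma}\label{lem:T}
Let $t^c\le s\le t$, and let $|\partial^\beta\theta_{\pm1}(y,p)|\le\rr(s,y)$ for $|\beta|\le n+1$. Then, for $|\alpha|\le n$,
\[
|\partial_x^\alpha T_0\theta_\eta|\lea\frac st\,\rr(t,x),\qquad|\partial_x^\alpha(T_\eta-T_0)\theta_\eta|\lea\ep_1s^{-7/6}\,\frac st\,\rr(t,x).
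\]
Suppose in addition that the mirrors exchange $\theta_1$ and $\theta_{-1}$. Then $\sum_\eta\eta\,T_0\theta_\eta$ and $\sum_\eta\eta\,(T_\eta-T_0)\theta_\eta$ satisfy these bounds with an extra factor $(s/t)^{7/10}$.
\end{lemma}

\begin{proof}
If $s\ge t-1$, then $\mathbf z(s)$ differs from the free trajectory by $\cO(t^{-7/6})$, and the claims are immediate. Otherwise Lemma \ref{lem:two} gives
\[
T_\eta\theta=\int\chi(p(t))\,\theta(\mathbf z(s))\det\nabla_wp(t)\,dw.
\]
The integrand is a smooth function of $y(s)$, $w$ and $q$, and setting $q=0$ gives $T_0\theta$. Under the integral sign we may replace $\nabla_x$ by $\cD$. Recall that $|\cD y(s)|+|\cD w|\les s/t$, and note that $(s/t)d_0\le d_1$. Put $j=0$ for $\alpha=0$, and $j=7/10$ otherwise. We obtain
\begin{equation}\label{Tb}
|\partial_x^\alpha T_0\theta|\lea\Big(\frac st\Big)^j\int\tilde\rr(s,y(s))\,dw,\qquad|\partial_x^\alpha(T_\eta-T_0)\theta|\lea\ep_1\int\tilde\rr(s,y(s))\,d_j\,dw.
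\end{equation}

For the odd combinations, \eqref{Tb} holds with $j=7/10$ also when $\alpha=0$. To see this, let $R$ be a mirror fixing $x$, with unit normal $\nu$. It exchanges the trajectories of the two species. So the odd combination equals the term $\eta=1$, with $\chi$ replaced by $\tilde\chi=\chi-\chi\circ R$. Since $x\cdot\nu=0$,
\[
|\tilde\chi(p_w)|\lea|w\cdot\nu|\le\min\Big(1,\frac{|y(s)|}{t-s}\Big)\les\Big(\frac st\Big)^{7/10}\br{y(s)/s}^{7/10}.
\]
In addition, $|\tilde\chi(p(t))-\tilde\chi(p_w)|\lea\ep_1d_1$. These two bounds give the claim.

It remains to apply Lemma \ref{lem:av} to \eqref{Tb}. For $j\le1$,
\[
\int\tilde\rr(s,y(s))\,d_j\,dw\les\frac st\,\rr\,\bigg[s^{-7/6}\Big(\frac st\Big)^j+\int_s^t\frac{\tau^{-7/6}(\tau/t)^j}{\tau-s+\tau^{1/3}}\,d\tau\bigg]\lea s^{-7/6}\Big(\frac st\Big)^{1+j}\rr.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
We have
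\begin{align*}
f&=(M_1-M_{-1}-2M^{(1)})+(h_+-h_--2h_L),\\
g&=(M_1+M_{-1}-2\mu)+(h_++h_--g_*).
\end{align*}
The first bracket in each line is acceptable by \eqref{M2}. With $s_0=t^c$,
\[
\int\chi h_\eta\,dp=T_\eta(s_0)h_\eta(s_0)+\int_{s_0}^tT_\eta(s)\sigma_\eta(s)\,ds,
\]
where the first term is taken with $z_\eta(s_0)$. The same formula with $T_0$ holds for $h_L$, with the source \eqref{hL}, and for $g_*$, with no source. All our constructions commute with $O(2)$. So the mirrors exchange the two signs of $\eta$ in $h_\eta$, $\sigma_\eta$ and $\sigma'_\eta$, and they change the sign of $h_L$.

\emph{Terms at time $s_0$.} By \eqref{Fcrude} and \eqref{M1}, the functions $h_\eta-g_*/2$ and $h_L$ are $O(\ep_1s_0^C\rr)$ at time $s_0$, together with $n+1$ derivatives. The function $g_*$ is $O(s_0^C\rr)$. The terms $T_0g_*$ cancel both in $f$ and in $g$. By Lemma \ref{lem:T}, what remains contributes $O(\ep_1t^{-1+\delta}\rr)$ to $g$ and $O(\ep_1t^{-17/10+\delta}\rr)$ to $f$.

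\emph{The terms $(T_\eta-T_0)\sigma_\eta$ and $T_0\sigma'_\eta$.} By \eqref{sigma} and Lemma \ref{lem:T}, these contribute
\[
\lea\ep_1\rr\int_{s_0}^ts^{-8/3+2a}\Big(\frac st\Big)^{1+j}ds,
\]
with $j=0$ for $g$ and $j=7/10$ for $f$. The results are $O(\ep_1t^{-1+\delta}\rr)$ and $O(\ep_1t^{-5/3+2a+\delta}\rr)$ respectively.

\emph{The leading part of $T_0\sigma_\eta$.} The terms containing $\partial_tA_r$ cancel in $g$ because they are odd in $\eta$. They cancel in $f$ against \eqref{hL}. What is left is
\[
\int_{s_0}^tT_0(s)\big(\varphi'\,v\cdot\nabla_x\Xi\big)\,ds,
\]
where
\[
\Xi=2Q+R_1+R_{-1}=\cO(s^{-1}\rr)\ \text{ for }g,\qquad\Xi=R_1-R_{-1}-2R^{(1)}=\cO(s^{-2}\rr)\ \text{ for }f.
\]
For $t-s\ge1$ we integrate by parts in $w$, which trades $\nabla_x$ for a factor $(t-s)^{-1}$. By \eqref{av1}, the integral is
\[
\lea\ep_1\rr\int_{s_0}^t\frac{s^{-i}}{\br{t-s}}\,\frac st\,ds\lea\ep_1t^{-i}\rr,
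\]
with $i=1$ for $g$ and $i=2$ for $f$.

Since $\delta<a/2$ and $5/3-2a-\delta>8/5+a$, the proposition follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s62}

Let $T_0$ be large. On $[0,T_0]$, the local theory gives \eqref{boot} with $C(T_0)\ep$ in place of $\ep_1$, and with $n+3\ell$ derivatives.

For $t\ge T_0$, Proposition \ref{prop:mom} gives the bounds on $f$ and $g$ in \eqref{boot} with $C\ep_1T_0^{-a/2}$ in place of $\ep_1$. For the field, split the integral of \eqref{duh} at $s=T_0$, and use \eqref{slow}. For $|\alpha|\le n$ this gives
\[
|\partial_x^\alpha(E,B)|\le\big(C(T_0)\ep+C\ep_1T_0^{-2a}\big)\br t^{-3/2}.
\]
The constant $C$ is independent of $T_0$ and $C_1$. Choose first $T_0$, then $C_1\gg C(T_0)$, and then $\ep_0$. Now \eqref{boot} holds with $\ep_1/2$ in place of $\ep_1$. By continuity and the continuation criterion, the solution is global and \eqref{boot} holds for all $t\ge0$. This proves \eqref{decay}.

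Define
\[
u_\infty=u(0)-\int_0^\infty e^{-is\omega}\cN(s)\,ds.
\]
The integral converges in $H^{n+1}$ by \eqref{wave}. Integrating \eqref{duh} over $s\ge t$ shows that $u-e^{it\omega}u_\infty$ is $O(\ep\br t^{-2+2a})$ in $L^\infty$. The same holds for its derivatives up to order $n+1$, and after applying a tame multiplier. Together with \eqref{wave} and \eqref{slow}, this gives the bounds on $E_{LD}$ and $B_{LD}$. Theorem \ref{thm1} is proved.

By the last estimate and \eqref{M1}--\eqref{M2}, we have $F_{LD,\pm}=h_\pm+O(\ep\br t^{-2+2a})$, where the error decays in $p$. By \eqref{sigma}, \eqref{flow} and \eqref{av1},
\[
\int|h_\pm|\,dp\les\br t^{-3}+\frac1{\br t}\int_0^t\frac{\br s^{-1/2+2a}}{(t-s+\br t^{1/3})^2}\,ds\les\br t^{-11/6+2a}\le\br t^{-9/5}.
\]
Finally let $t'\ge t$. By \eqref{flow}, the characteristic through $(x+t'v,p)$ at time $t'$ passes at time $t$ through
\[
\big(x+tv+O(\ep\br t^{-1/6}),\ p+O(\ep\br t^{-7/6})\big).
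\]
By \eqref{Fcrude}, $\tn F_\pm$ is bounded. Hence
\[
|F_\pm(t',x+t'v,p)-F_\pm(t,x+tv,p)|\les\ep\br t^{-1/6}.
\]
Letting $t'\to\infty$ proves Theorem \ref{thm2}.\qed

\end{document}
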